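\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\pP}{\widetilde{\Pr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\W}{\mathsf W}
\newcommand{\R}{\mathsf R}
\newcommand{\ba}{\mathbf a}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\new}{new}
\DeclareMathOperator{\hist}{hist}
\DeclareMathOperator{\sgn}{sgn}

\title{Tropical rounding and the approximability of periodic timetables}
\author{Claude}
\date{Autonomous unpublished manuscript}

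\begin{document}
\maketitle

\begin{abstract}
In the Periodic Event Scheduling Problem (PESP) one seeks a periodic timetable of minimum weighted slack.
We consider instances with $n$ events and period $T$ whose activities are all fixed or free, so that the whole difficulty lies in the objective.
We give a randomised quasi-polynomial algorithm with approximation factor
\[
\exp\bigl(O\bigl((\log n)^{1/3}(\log\log n)^{2/3}\bigr)\bigr)\cdot\log T,
\]
and a polynomial one with factor $O(n^\varepsilon\log T)$ for every fixed $\varepsilon>0$.
The period may be given in binary.
The main tool is a rounding theorem for Sherali--Adams relaxations of integer potentials, which controls the violation probabilities of all difference constraints at once.
Its proof uses nested tropical sums, and the exponent $1/3$ comes from coordinating different branches of the recursion.
The same guarantees follow for negative cycle deletion, length-bounded cuts, and the discrete time-cost tradeoff problem.
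\end{abstract}

\section{Introduction}

Passengers judge a timetable largely by the time they lose waiting.
For periodically operated networks, minimising this time is modelled by the Periodic Event Scheduling Problem (PESP) of Serafini and Ukovich \cite{SU}.
Deciding feasibility is NP-complete \cite{Odijk}, so no approximation guarantee can be expected for arbitrary instances.
This obstacle disappears for the \emph{reduced} instances of \cite{PS}, in which every activity is either fixed, like a drive, or free, like a transfer.
The usual methods include the modulo network simplex \cite{NO}, matchings \cite{PS}, and integer programming over cycle bases \cite{LP}.
Approximation has been studied for the number of satisfied constraints \cite{Liebchen}, but we know of no published subpolynomial guarantee for the weighted slack.

Bortoletto, Lindner and Masing \cite{BLM} showed that the feasible timetables form a disjoint union of polytropes, indexed by the lattice points of a zonotope.
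On a single polytrope PESP is a linear program.
The question is therefore how to find a good polytrope among exponentially many, and they propose a local search for this purpose.
The aim of this paper is to find one that is provably good.
For reduced instances we come within a factor of
\[
\exp\bigl(O\bigl((\log n)^{1/3}(\log\log n)^{2/3}\bigr)\bigr)\cdot\log T
\]
of the minimum weighted slack, in quasi-polynomial time (Theorem~\ref{thm:pesp}).

Polytropes are described by difference constraints, and the core of the task is to violate a lightest possible subset of such constraints.
This problem has been studied in parameterised complexity \cite{BGMM}, and it contains two classical problems with wide approximability gaps.
For length-bounded edge cuts the best published factor that we know is $O(n^{2/3})$ \cite{Baier}.
For the deadline version of the discrete time-cost tradeoff problem it is half the depth of the project \cite{DHV}, or the largest duration \cite{Skutella}.
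Under the Unique Games Conjecture neither admits a constant factor \cite{Lee,Svensson}.
We introduce the problems and their relaxation in Section~\ref{sec:context}.

In Section~\ref{sec:rounding} we construct the rounding.
Its outer form, a random threshold on a time-expanded copy of the events, is familiar from labelling problems with convex costs \cite{CKNZ}.
The function being thresholded is a nested maximum of shifted local functions.
The shifts are exponentially distributed, as in the clustering of Miller, Peng and Xu \cite{MPX}.
The local functions are composed with ever finer staircases, in the spirit of Nash's corrugations \cite{Nash}.

Section~\ref{sec:analysis} contains the analysis.
The recursion has two main branches, and treating them independently loses a constant factor per step.
Balancing depth against step size, as in \cite{AKPW}, would then give $2^{O(\sqrt{\log n})}$.
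To go below this, we let each branch simulate some of its relatives and stay inactive wherever they contradict it.
In Section~\ref{sec:timetables} we return to timetables by way of a fundamental cycle basis, and Section~\ref{sec:outlook} gives an outlook.

\section{Periodic Timetables and Potentials}\label{sec:context}

\subsection{The Periodic Event Scheduling Problem}

We write $[x]_T$ for the residue of $x$ in $[0,T)$.

\begin{definition}
A \emph{PESP instance} $(G,T,\ell,u,w)$ consists of a digraph $G=(V,A)$ on $n$ events, a period $T\ge2$, and nonnegative integer vectors $\ell,u,w$ indexed by $A$.
The \emph{slack} of a timetable $\pi\in\Z^V$ on the arc $a=(v,v')$ is $y_a=[\pi_{v'}-\pi_v-\ell_a]_T$.
The task is to minimise $w^\top y$ subject to $y\le u-\ell$.
The instance is \emph{reduced} if every arc is \emph{fixed} ($u_a=\ell_a$) or \emph{free} ($u_a-\ell_a=T-1$).
\end{definition}

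Restricting to integral timetables does not change the optimum \cite{Odijk}.
A factor for the slack is also a factor for the weighted tension $w^\top(y+\ell)$.

\begin{example}\label{ex:triangle}
Take a directed triangle of free arcs with unit weights and $T=10$.
For $\ell=(3,3,3)$ the minimum slack is $1$, and for $\ell=(3,3,5)$ it is $9$.
In both cases the lower bounds sum to within $1$ of the period, but a transfer that is narrowly missed costs almost a full period.
\end{example}

\subsection{Difference Constraints}

The next problem isolates this asymmetry.

\begin{definition}
In the \emph{minimum violation problem} we are given constraints $\pi_{v'}-\pi_v\le c$ on $n$ variables, each with an integer $c$ and a weight in $\Z_{\ge0}\cup\{\infty\}$.
We seek a potential $\pi\in\Z^V$ that minimises the total weight of the violated constraints.
\end{definition}

Equivalently, one deletes a lightest set of arcs meeting all negative cycles.
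We use the relaxation of Sherali and Adams \cite{SA} in the following form.

\begin{definition}
A \emph{pseudo-distribution of degree $D$} assigns to every $U\subseteq V$ with $|U|\le D$ a probability distribution of $(\pi_v)_{v\in U}\in\{0,\dots,n\}^U$, consistently under taking marginals.
\end{definition}

One can optimise over pseudo-distributions by a linear program of size $n^{O(D)}$.
We write $\pE$ and $\pP$ for expectations and probabilities of expressions in at most $D$ of the variables.
These expressions may also involve independent auxiliary variables with finitely many values.
Each such computation takes place in an ordinary probability space.
The symbols $\E$ and $\Pr$ refer to the random choices of the algorithm.

\section{The Tropical Rounding of Potentials}\label{sec:rounding}

\subsection{Parameters and Points}

By adding unused variables we may assume that $n$ exceeds a large constant.
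Fix an integer $g\ge2$ and a power of two $K$ with $(\log_2n)^{10g}\le K\le n$.
Put
\begin{equation}\label{eq:parameters}
\begin{gathered}
H=\lceil\log_Kn\rceil,\qquad \tau=20H,\qquad J=H+\tau,\qquad \rho_j=K^{H-j},\\
D=gJ+2,\qquad \alpha=K^{12}(6g\tau)^{\lceil H/g\rceil}.
\end{gathered}
\end{equation}
Then $g,J\le\log_2n$, so $K$ exceeds any fixed multiple of $(3J)^{g+1}$ and of $(\log_2n)^5$.
We use this without further comment.

Fix a pseudo-distribution of degree $D$, and let $L=K^2\rho_0\le n^4$.
A \emph{point} is a pair $p=(v,s)$ with $v\in V$ and $s\in\{0,\dots,L/2\}$.
It carries the variable
\[
X_p=\pi_v+s\in[0,L].
\]
There are at most $n^5$ points.
For $s\ge1$ we write $p^-=(v,s-1)$.

The constraint $\pi_{v'}-\pi_v\le c$ says that $X_{(v',s)}\le X_{(v,s+c)}$.
We will build a random function $F$ on the points that stays close to $p\mapsto\pE X_p$, and for which $F(p)>F(q)$ is unlikely whenever $X_p>X_q$ is.
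The rounded potential records the time at which $F(v,\cdot)$ passes a random threshold.

The idea of the recursion is as follows.
For points $p$ close to an \emph{anchor} point $a$, the variable $X_p$ usually lies in a short window around $X_a$.
We split the function into the part inside the window and the rest.
The window part has a $K$ times smaller range.
The rest hardly depends on $s$, so we can afford to compose it with a staircase that is mostly flat.

\subsection{Calls and Words}

\begin{definition}
A \emph{call} of \emph{level} $t\le\tau$ and \emph{scale} $i\le H$ consists of a weight $\kappa\in(0,1]$ and variables $Y_p=\varphi(X_p)$, where $\varphi$ is nondecreasing, $1$-Lipschitz, and takes values in $[0,K^2\rho_i]$.
The map $\varphi$ may depend on the values $X_a$ at previously chosen anchors and on auxiliary variables.
The \emph{target} of the call is $h(p)=\kappa\,\pE Y_p$, and its \emph{depth} is $j=t+i$.
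The call is a \emph{leaf} if $t=\tau$ or $i=H$.
\end{definition}

The initial call has $t=i=0$, $\kappa=1$ and $Y=X$.
Now fix a call $(\kappa,Y)$ of level $t_0$ and scale $i_0$ that is not a leaf, and let $i_1=\min\{i_0+g,H\}$.
The steps within this call are indexed by words in the letters $\W$ (window) and $\R$ (rest).

\begin{definition}
The level $t(\nu)$ of a word $\nu$ is $t_0$ plus its number of letters $\R$, and its scale $i(\nu)$ is $i_0$ plus its number of letters $\W$.
The word is \emph{inner} if $t(\nu)<\tau$ and $i(\nu)<i_1$.
It is \emph{terminal} if it is not inner but arises by appending one letter to an inner word.

If $\nu$ contains a $\W$, its \emph{supervisor} $\nu^*$ is obtained by deleting the last $\W$.
The \emph{chain} of $\nu$ is $\ch(\nu)=\{\nu,\nu^*,\nu^{**},\dots\}$, and $\hist(\nu)$ is the union of the chains of all prefixes of $\nu$, including $\nu$.
Finally, $\new(\nu)=\{\nu\}$ if $\nu$ ends in $\W$, and $\new(\nu)=\ch(\nu)$ otherwise.
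\end{definition}

\begin{example}
The chain of $\R\W\R\W$ is $\{\R\W\R\W,\R\W\R,\R\R\}$.
The word $\R\R$ is not a prefix of $\R\W\R\W$, so it belongs to another branch of the recursion.
\end{example}

The words of a chain have equal levels and distinct scales, and the chain of an inner word has at most $g$ members.
Moreover,
\[
\ch(\nu\W)=\{\nu\W\}\cup\ch(\nu),\qquad \ch(\nu\R)=\{\sigma\R\mid\sigma\in\ch(\nu)\}.
\]
It follows that $\hist(\nu)$ is closed under taking prefixes and supervisors, and that each of its words is new for exactly one prefix of $\nu$.

At the inner word $\nu$ we choose an anchor point $a_\sigma$ for every $\sigma\in\new(\nu)$.
After that, every word of $\hist(\nu)$ has an anchor.
The algorithm will go through all possible choices.

\subsection{Windows}

For $i_0\le i<i_1$, the \emph{$i$-grid} cuts the real line into half-open cells of length $K\rho_i/2$.
It is shifted by a uniform element of $\rho_i\cdot\{0,\dots,K/2-1\}$.
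These shifts are fresh auxiliary variables of the call, and $\pE$ averages over them.
We write $|\cdot|$ for the length of a set, and $[z,z']$ for the interval between two numbers given in either order.

\begin{definition}\label{def:windows}
We define sets $I_\nu$, $\Lambda_\nu$, $M_\nu$, all equal to $[0,K^2\rho_{i_0}]$ for the empty word.
Let $\nu$ be inner, of scale $i$.
Its \emph{reach} is
\[
B_\nu=\bigl\{z\in I_\nu \bigm| |\Lambda_\nu\cap[z,Y_{a_\nu}]|\le\rho_i\bigr\}.
\]
The word $\nu$ is \emph{live} if it contains no $\W$, or if $\nu^*$ is live and $B_{\nu^*}$ meets $I_\nu$.

If $\nu$ is live, let $C_\nu$ be the part of $M_\nu$ lying in cells of the $i$-grid that meet $B_\nu$, and let $\Lambda_{\nu\R}=\Lambda_\nu\setminus B_\nu$.
Otherwise let $C_\nu=\varnothing$ and $\Lambda_{\nu\R}=\Lambda_\nu$.
In both cases,
\[
I_{\nu\R}=I_\nu,\qquad M_{\nu\R}=M_\nu\setminus C_\nu,\qquad I_{\nu\W}=\Lambda_{\nu\W}=M_{\nu\W}=C_\nu .
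\]
\end{definition}

Here $I_\nu$ is the current window and $M_\nu$ is the part of it for which $\nu$ is responsible.
The set $\Lambda_\nu$ serves to measure distances.
All objects defined at $\nu$ are functions of the grids and of the values $Y_{a_\sigma}$ for $\sigma\in\hist(\nu)$.

\begin{lemma}\label{lem:windows}
Let $\nu$ be a word of scale $i$, which in (b) and (c) is inner.
\begin{enumerate}[(a)]
\item $I_\nu$ is an interval of length at most $K^2\rho_i$, and $M_\nu\subseteq\Lambda_\nu\subseteq I_\nu\subseteq I_\sigma$ for all $\sigma\in\ch(\nu)$.
\item $B_\nu$ and the liveness of $\nu$ do not depend on the $i$-grid. The set $B_\nu$ meets at most two of its cells, and it meets two with probability at most $5\tau/K$ over the shift.
\item Every $z\in\Lambda_{\nu\R}$ lies in $I_\sigma\setminus B_\sigma$ for some $\sigma\in\ch(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) and (b) by induction on the length of $\nu$.
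The sets $I_\nu,\Lambda_\nu,B_\nu$ and liveness involve only grids of index below $i$.
Each letter $\R$ removes length at most $2\rho_i$ from $\Lambda$, and $|B_\nu\cap\Lambda_\nu|\le2\rho_i$.
Hence $B_\nu$ is an interval of length at most $2\tau\rho_i$.
It contains at most $2\tau+1$ multiples of $\rho_i$, each of which is a cell boundary with probability $2/K$.
This gives (b).

The set $M_\nu$ is $I_\nu$ with some whole cells removed.
So $C_\nu$ is the intersection of $I_\nu$ with at most two adjacent cells, an interval of length at most $K\rho_i=K^2\rho_{i+1}$.
The inclusions $M\subseteq\Lambda\subseteq I$ are preserved because $C_\nu\supseteq M_\nu\cap B_\nu$ when $\nu$ is live.
For $\nu=\mu\W\R^k$ we have $I_\nu=C_\mu\subseteq I_\mu=I_{\nu^*}$.

For (c), note that $z\in I_\sigma$ for all $\sigma\in\ch(\nu)$.
If $z$ also lay in every $B_\sigma$, all words of the chain would be live, by induction from the one without $\W$.
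Then $z\in B_\nu$ would have been removed from $\Lambda_\nu$.
\end{proof}

\subsection{Splitting the Target}

The word $\nu$ must compare distances in $\Lambda_\sigma$ for every $\sigma$ in its chain.
To keep all functions monotone, it carries a small reserve of density on these sets.
For $\nu$ of level $t$ and scale $i$, put
\[
\Gamma_\nu=\sum_{\sigma\in\ch(\nu)}K^{i(\sigma)-i}\,\one_{\Lambda_\sigma},
\qquad
c_\nu=\begin{cases}JK^{-3}(\tau-t)(3\tau)^{i_1-i-1}&\text{if $\nu$ is inner},\\0&\text{if $\nu$ is terminal},\end{cases}
\]
and $f_\nu=\one_{M_\nu}+c_\nu\Gamma_\nu$.
For inner $\nu$ the definitions give
\begin{equation}\label{eq:reserve}
\begin{gathered}
\Gamma_\nu\le2,\qquad \int\Gamma_\nu\le gK^2\rho_i,\qquad \Gamma_{\nu\R}\le\Gamma_\nu,\qquad \Gamma_{\nu\W}=\one_{C_\nu}+\Gamma_\nu/K\le2\Gamma_\nu,\\
JK^{-3}\le c_\nu\le K^{-2},\qquad c_\nu-c_{\nu\R}-2c_{\nu\W}\ge K^{-3}.
\end{gathered}
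\end{equation}
Let $\kappa'=\kappa/(1+c_\varnothing)$, where $\varnothing$ is the empty word, and write
\[
\langle f\rangle(p)=\kappa'\,\pE\int_0^{Y_p}f(z)\,dz .
\]
The \emph{target} of $\nu$ is $\langle f_\nu\rangle$.
For the empty word this is the target of the call.
We measure distances between points by
\[
d_\sigma(p,a)=\kappa'\,\pE\,\bigl|\Lambda_\sigma\cap[Y_p,Y_a]\bigr|,\qquad
\delta_\sigma(p,a)=\frac{d_\sigma(p,a)}{K^3\rho_{t(\sigma)+i(\sigma)}} .
\]
For $\sigma\in\new(\nu)$ these numbers are determined before the anchors at $\nu$ are chosen.

Fix an inner word $\nu$ of level $t$, scale $i$ and depth $j=t+i$, and a tuple $\ba=(a_\sigma)_{\sigma\in\new(\nu)}$.
Define the \emph{remainder}
\[
r=c_\nu\Gamma_\nu-c_{\nu\W}\Gamma_{\nu\W}-c_{\nu\R}\Gamma_{\nu\R}
+K^{-3}\sum_{\sigma\in\new(\nu)}K^{i(\sigma)-i}\,\one_{\Lambda_\sigma}\,\sgn(Y_{a_\sigma}-\cdot\,).
\]
By \eqref{eq:reserve} we have $0\le r\le2c_\nu\Gamma_\nu$.
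We split it as
\[
r^\W=\min\Bigl\{r,\ 2c_\nu\sum_{\sigma\in\ch(\nu)}K^{i(\sigma)-i}\,\one_{\Lambda_\sigma\cap B_\sigma}\Bigr\},\qquad r^\R=r-r^\W .
\]
Then $\int r^\W\le4gc_\nu\rho_i$.
Since $\Lambda_\sigma\setminus B_\sigma\subseteq\Lambda_{\sigma\R}$, we also have $0\le r^\R\le2c_\nu\Gamma_{\nu\R}$.

\begin{definition}
The pair $(\nu,\ba)$ has four \emph{children}.
The two $\W$-children have level $t$, scale $i+1$, and targets $\langle f_{\nu\W}\rangle$ and $\langle r^\W\rangle$.
The two $\R$-children have level $t+1$, scale $i$, and targets $\langle f_{\nu\R}\rangle$ and $\langle r^\R\rangle$.
They are realised as follows.
\begin{enumerate}[(i)]
\item An inner word $\nu\W$ or $\nu\R$ is the next step of the same call.
\item A terminal word $\mu$ starts a new call, with weight $\kappa'$ and variables $|M_\mu\cap[0,Y_p]|$.
\item Each $r'\in\{r^\W,r^\R\}$ starts a \emph{remainder call}, with weight $\kappa'/K$ and variables $K\int_0^{Y_p}r'$.
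\end{enumerate}
\end{definition}

The range and Lipschitz conditions for the new calls follow from Lemma~\ref{lem:windows}(a), from \eqref{eq:reserve}, and from the bounds just stated.

\begin{lemma}\label{lem:split}
Let $h$ be the target of $\nu$, and let $h_1,\dots,h_4$ be those of the children.
There is an explicit constant $\gamma_\ba$ such that for all $p$,
\[
\sum_{k=1}^4h_k(p)-\gamma_\ba=h(p)-\rho_j\sum_{\sigma\in\new(\nu)}\delta_\sigma(p,a_\sigma).
\]
Moreover, $f_{\nu\W}+f_{\nu\R}+r\le(1+1/J)f_\nu$.
\end{lemma}

\begin{proof}
The sets $M_{\nu\W}$ and $M_{\nu\R}$ partition $M_\nu$.
So $f_{\nu\W}+f_{\nu\R}+r-f_\nu$ is the last term in the definition of $r$, which is at most $K^{-3}\Gamma_\nu\le f_\nu/J$.
The identity follows from $K^{i(\sigma)-i}=\rho_j/\rho_{t+i(\sigma)}$ and
\[
\bigl\langle\one_{\Lambda_\sigma}\sgn(Y_a-\cdot\,)\bigr\rangle(p)=\langle\one_{\Lambda_\sigma}\rangle(a)-d_\sigma(p,a).\qedhere
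\]
\end{proof}

\subsection{Staircases and Tropical Sums}

A \emph{staircase of period $\rho$} is the random function
\[
S(y)=\int_0^yK\cdot\one\bigl[\,[z-\phi]_\rho<\rho/K\,\bigr]\,dz,
\]
with $\phi$ uniform in $[0,\rho)$.
It is nondecreasing and $K$-Lipschitz, and $|S(y)-y|\le\rho$.
For $y>y'$,
\begin{equation}\label{eq:stair}
\E\bigl[S(y)-S(y')\bigr]=y-y',\qquad \Pr\bigl[S(y)>S(y')\bigr]\le\frac1K+\frac{y-y'}\rho .
\end{equation}

A \emph{node} is a leaf or an inner word of a call, together with all anchors chosen before it.
A call that is not a leaf is identified with its empty word.

\begin{definition}
We assign a random function $F$ to each node, with target $h$ and depth $j$.
At a leaf of scale $H$, let $F=\rho_j\lfloor h/\rho_j+\phi\rfloor$ with $\phi$ uniform in $[0,1)$.
At any other leaf, let $F=h$.

At an inner word $\nu$, let $F_1,F_2$ be the functions of the $\W$-children of $(\nu,\ba)$, and $F_3,F_4$ those of its $\R$-children.
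With staircases $S_3,S_4$ of period $\rho_j$, put
\[
G_\ba=F_1+F_2+S_3\circ F_3+S_4\circ F_4-\gamma_\ba,\qquad
F=\max_\ba\Bigl(G_\ba+\rho_j\sum_{\sigma\in\new(\nu)}\xi_{\sigma,a_\sigma}\Bigr).
\]
Here each $\xi_{\sigma,a}$ is exponential with mean $\lambda=12gJ$, conditioned on being at most $7\lambda\ln n$.
All these random choices, at all nodes, are independent.
\end{definition}

A path of the recursion has at most $J$ steps and at most $gJ$ anchors.
Degree $D$ therefore suffices for all anchors of a path together with two further events.
There are $n^{O(D)}$ nodes, and each $\pE$ is a sum of $n^{O(D)}$ terms.

\begin{lemma}\label{lem:accuracy}
At every node, $|F-h|\le K\rho_j$.
If $\pP[X_p>X_q]=0$, then $F(p)\le F(q)$.
At an inner word,
\begin{equation}\label{eq:score}
\Bigl|G_\ba(p)-h(p)+\rho_j\sum_{\sigma\in\new(\nu)}\delta_\sigma(p,a_\sigma)\Bigr|\le6\rho_j .
\end{equation}
\end{lemma}

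\begin{proof}
Both claims are clear at leaves, and monotonicity is preserved by sums, staircases and maxima.
By induction each child has error at most $K\rho_{j+1}=\rho_j$, and each staircase adds at most $\rho_j$.
With Lemma~\ref{lem:split} this gives \eqref{eq:score}.
Choosing all anchors equal to $p$ shows $F(p)\ge h(p)-6\rho_j$.
In the other direction, $F(p)\le h(p)+(6+7g\lambda\ln n)\rho_j\le h(p)+K\rho_j$.
\end{proof}

\section{The Probability of a Violation}\label{sec:analysis}

Fix points $p,q$ such that $p^-$ exists.
For a function $F$ on the points write
\[
\Delta F=F(p)-F(q),\qquad \partial F=F(p)-F(p^-).
\]
By Lemma~\ref{lem:accuracy}, $\partial F\ge0$ at every node.

\subsection{The Winning Anchors}

Let $Q_\sigma(a)$ be the probability that $a$ maximises $\xi_a-\delta_\sigma(p,a)$ when the $\xi_a$ are independent \emph{unconditioned} exponentials of mean $\lambda$.
At an inner word $\nu$, put $Q(\ba)=\prod_{\sigma\in\new(\nu)}Q_\sigma(a_\sigma)$.
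An anchor $a_\sigma$ is \emph{near} if $\delta_\sigma(p,a_\sigma)\le K$.
A tuple or node is near if all its anchors are.

\begin{lemma}\label{lem:select}
Let $\Psi\ge0$ be nondecreasing in both arguments.
At every inner word,
\[
\E\,\Psi(\Delta F,\partial F)\le e^{2/J}\sum_{\ba\text{ near}}Q(\ba)\;\E\,\Psi(\Delta G_\ba,\partial G_\ba).
\]
\end{lemma}

\begin{proof}
Let $\ba$ attain the maximum at $p$.
Then $\Delta F\le\Delta G_\ba$ and $\partial F\le\partial G_\ba$.
By \eqref{eq:score}, each $a_\sigma$ maximises $\xi_{\sigma,a}-\delta_\sigma(p,a)$ up to an additive $12$.
Call a tuple with this property a candidate.
Comparison with $a=p$ shows that candidates are near.
Being a candidate depends only on the shifts $\xi$ at this node, so it is independent of $G_\ba$.

For an unconditioned exponential, $\Pr[\xi\ge x-12]\le e^{12/\lambda}\Pr[\xi\ge x]$ for all real $x$.
For each $\sigma$, the event on which the shifts are conditioned has probability at least $1-n^{-2}$.
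Hence $\ba$ is a candidate with probability at most
\[
(1-n^{-2})^{-g}e^{12g/\lambda}\,Q(\ba)\le e^{2/J}Q(\ba).
\]
Summing over the candidates gives the claim.
\end{proof}

\subsection{Slopes}

The next lemma shows that the rest is flat enough to pay for the staircases.

\begin{lemma}\label{lem:slope}
At every node, $\E\,\partial F\le e^3\,\partial h$.
At a near node of level $t$, $\partial h\le eK^{6-t}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, $\sum_k\partial h_k\le(1+1/J)\,\partial h$.
Staircases and the rounding at leaves preserve expected increments.
So Lemma~\ref{lem:select} gives $\E\,\partial F\le e^{3(J-j)/J}\partial h$, by induction from the leaves.

For the second claim we show $\partial h\le e^{j/J}K^{6-t}$, starting from the initial call, where $\partial h=1$.
The bound passes to $\W$-children by Lemma~\ref{lem:split}.
Consider an $\R$-child of an inner word $\nu$ of level $t$, with all anchors near.
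Its density $f_{\nu\R}$ or $r^\R$ is at most $2\Gamma_{\nu\R}\le4$, and it is supported on the sets $\Lambda_{\mu\R}$ with $\mu\in\ch(\nu)$.

Suppose that this support meets the interval $[Y_{p^-},Y_p]$, whose length is at most $1$.
By Lemma~\ref{lem:windows}(c), the interval meets $I_\sigma\setminus B_\sigma$ for some $\sigma\in\ch(\nu)$.
As $\rho_{i(\sigma)}\ge K$, this implies
\[
\bigl|\Lambda_\sigma\cap[Y_p,Y_{a_\sigma}]\bigr|>\rho_{i(\sigma)}-1\ge\rho_{i(\sigma)}/2 .
\]
Nearness means $d_\sigma(p,a_\sigma)\le K^{4-t}\rho_{i(\sigma)}$.
By Markov's inequality, the target $h'$ of the child satisfies
\[
\partial h'\le4\sum_{\sigma\in\ch(\nu)}\frac{2d_\sigma(p,a_\sigma)}{\rho_{i(\sigma)}}\le8gK^{4-t}\le K^{6-(t+1)} .\qedhere
\]
\end{proof}

\subsection{Counting Live Words}

The \emph{charge} of a call $(\kappa,Y)$ is $\chi=\kappa\,\pP[Y_p>Y_q]$.
Consider the random subtree of the recursion that draws one tuple from $Q$ at each inner word and keeps all four children.
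We write $\E_Q$ for the expectation over this subtree.
A call can have about $\tau^g/g!$ words, but only $O(g\tau)$ of them are live on average.

\begin{lemma}\label{lem:live}
For every call of charge $\chi$ that is not a leaf, the calls started by its terminal words have expected total charge at most $3g\tau\chi$.
\end{lemma}

\begin{proof}
For an inner word $\sigma$ put
\[
m(\sigma)=\E_Q\,\pP\bigl[\sigma\text{ is live and }Y_p>Y_q\bigr].
\]
Along the path to $\nu$, the anchors of $\hist(\nu)$ have joint law $\prod_{\sigma\in\hist(\nu)}Q_\sigma(a_\sigma)$.
The distribution $Q_\sigma$ depends only on the anchors of $\hist(\sigma)\setminus\{\sigma\}$, by a rule that does not involve $\nu$.
Thus for $\sigma\in\hist(\nu)$, the anchors of $\hist(\sigma)$ have the same law on the path to $\nu$ as on the path to $\sigma$.
They are independent of the grids, because the distances $d_\sigma$ are averages over the grids.

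Let $\sigma$ be an inner word of scale $i<i_1-1$, and write $\sigma=\mu\R^k$, where $\mu$ is empty or ends in $\W$.
The words supervised by $\sigma$ are
\[
\nu_l=\mu\R^l\W\R^{k-l},\qquad 0\le l\le k .
\]
The word $\nu_l$ is live exactly when $\sigma$ is live and $B_\sigma$ meets $I_{\nu_l}=C_{\mu\R^l}$.
These events involve only the anchors of $\hist(\sigma)$.
By the previous paragraph, we may evaluate all $m(\nu_l)$ on one common choice of those anchors.

A cell of the $i$-grid meets at most one of the sets $C_{\mu\R^l}$, since the first of them to meet it removes the whole cell from $M$.
So the number of live $\nu_l$ is at most the number of cells meeting $B_\sigma$, and it is zero unless $\sigma$ is live.
Lemma~\ref{lem:windows}(b) gives
\[
\sum_{\nu^*=\sigma}m(\nu)\le\Bigl(1+\frac{5\tau}K\Bigr)m(\sigma).
\]
Each level has a single word of scale $i_0$, and $(1+5\tau/K)^g\le2$.
Hence the inner words of any given level and scale have $\sum m\le2\pP[Y_p>Y_q]$.
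There are at most $g\tau$ pairs of a level and a scale.

One terminal word contains no $\W$, and its charge is at most $\chi$.
Every other terminal word has the form $\mu\W\R^k$ and is determined by the inner word $\mu$.
Its set $M$ is contained in $C_\mu$, which is empty unless $\mu$ is live.
Its expected charge is therefore at most $\kappa\,m(\mu)$.
The total is at most $(1+2g\tau)\chi$.
\end{proof}

\begin{corollary}\label{cor:leaves}
The leaves below a call of scale $i$ and charge $\chi$ have expected total charge at most $N_i\chi$, where $N_i=(6g\tau)^{\lceil(H-i)/g\rceil}$.
\end{corollary}

\begin{proof}
We use downward induction on the depth.
A terminal word starts either a leaf or a call of scale $i+g$.
By Lemma~\ref{lem:live}, these contribute at most $3g\tau\chi\cdot N_i/(6g\tau)=N_i\chi/2$.
There are at most $g\tau^g$ inner words.
Each starts two remainder calls, of scale at least $i$ and charge at most $\chi/K$.
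These contribute at most $2g\tau^gN_i\chi/K\le N_i\chi/2$.
\end{proof}

\subsection{The Rounding Theorem}

\begin{lemma}\label{lem:main}
The function $F$ of the initial call satisfies
\[
\E\bigl[\one[\Delta F>0]\cdot\partial F\bigr]\le\tfrac12\bigl(\alpha\,\pP[X_p>X_q]+n^{-4}\bigr).
\]
\end{lemma}

\begin{proof}
The function $Z_j(x)=\one[x>0]+j\,x^+/\rho_j$ is nondecreasing and subadditive, and $Z_j\le Z_{j+1}$.
For a staircase $S$ of period $\rho_j$, \eqref{eq:stair} gives
\begin{equation}\label{eq:Z}
\E\,Z_j\bigl(S(y)-S(y')\bigr)\le\frac1K\,Z_{j+1}(y-y').
\end{equation}
For a node of level $t$ and depth $j$, define
\[
\Phi=\E\bigl[Z_j(\Delta F)\,(\partial F+jK^{7-t})\bigr].
\]
At the initial call this is the quantity to be bounded.

\emph{Inner words.}
Take a near inner word and a near tuple $\ba$.
Write $G_\ba+\gamma_\ba=G_1+\dots+G_4$ for the four independent summands, and $\Phi_k$ for the value of $\Phi$ at the $k$-th child.
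By Lemmas~\ref{lem:split} and~\ref{lem:slope}, $\sum_l\E\,\partial G_l\le e^5K^{6-t}\le K^{7-t}$.
Subadditivity and independence yield
\[
\E\bigl[Z_j(\Delta G_\ba)(\partial G_\ba+jK^{7-t})\bigr]\le\sum_{k=1}^4\E\bigl[Z_j(\Delta G_k)\bigl(\partial G_k+(j+1)K^{7-t}\bigr)\bigr].
\]
For a $\W$-child the $k$-th term is at most $\Phi_k$.
For an $\R$-child,
\[
\partial G_k+(j+1)K^{7-t}\le K\bigl(\partial F_k+(j+1)K^{7-(t+1)}\bigr).
\]
The right-hand side does not involve the staircase, so \eqref{eq:Z} cancels the factor $K$, and the term is again at most $\Phi_k$.
By Lemma~\ref{lem:select},
\begin{equation}\label{eq:recursion}
\Phi\le e^{2/J}\sum_{\ba\text{ near}}Q(\ba)\sum_{k=1}^4\Phi_k .
\end{equation}

\emph{Leaves.}
At a near leaf of level $t$, scale $i$ and charge $\chi$,
\[
\E(\Delta F)^+=(\Delta h)^+\le K^2\rho_i\chi=K^{t+2}\rho_j\chi .
\]
If $i=H$, the rounding unit is $\rho_j=K^{-t}$.
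So for both kinds of leaves, Lemma~\ref{lem:slope} gives $\partial F+jK^{7-t}\le K^{8-t}$.
If $i=H$, then $\Delta F$ is a multiple of $\rho_j$, whence $Z_j(\Delta F)\le(j+1)(\Delta F)^+/\rho_j$.
Otherwise $t=\tau$, and we bound the indicator in $Z_j$ by $1$.
In both cases
\[
\Phi\le K^{11}\chi+K^{8-\tau}.
\]

The random subtree has at most $4^J\le K^H$ leaves.
Unrolling \eqref{eq:recursion} and using Corollary~\ref{cor:leaves}, we find at the initial call
\[
\Phi\le e^2\bigl(K^{11}N_0\,\pP[X_p>X_q]+K^{8-19H}\bigr).
\]
The claim follows from $\alpha=K^{12}N_0$ and $K^H\ge n$.
\end{proof}

\begin{theorem}\label{thm:rounding}
Let $D$ and $\alpha$ be as in \eqref{eq:parameters}.
Given a pseudo-distribution of degree $D$, one can sample $\hat\pi\in\Z^V$ with $n^{O(D)}$ arithmetic operations such that, for all $v,v'\in V$ and $c\in\Z$,
\[
\Pr[\hat\pi_{v'}-\hat\pi_v>c]\le\alpha\,\pP[\pi_{v'}-\pi_v>c]+n^{-4}.
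\]
If $\pP[\pi_{v'}-\pi_v>c]=0$, then $\hat\pi_{v'}-\hat\pi_v\le c$ always holds.
\end{theorem}

\begin{proof}
Draw $\theta$ uniformly from $[L/8,3L/8]$.
Let $s_v$ be the least $s$ with $F(v,s)\ge\theta$, and put $\hat\pi_v=-s_v$.
By Lemma~\ref{lem:accuracy}, $|F(v,s)-s|\le n+L/K$, and $n\le L/K^2$.
So $s_v$ exists and lies in $[L/16,7L/16]$.

It suffices to treat $|c|\le n$.
For $s\in[L/16,7L/16]$ let $p=(v',s)$ and $q=(v,s+c)$, so that $X_p>X_q$ is the event $\pi_{v'}-\pi_v>c$.
If $\hat\pi_{v'}-\hat\pi_v>c$ and $s_{v'}=s$, then $s+c<s_v$, and therefore
\[
F(p^-)<\theta\le F(p)\quad\text{and}\quad F(q)<F(p).
\]
This has probability at most $\frac4L\,\E[\one[\Delta F>0]\,\partial F]$.
Summing Lemma~\ref{lem:main} over the at most $L/2$ values of $s$ gives the bound.
The last statement follows from the monotonicity in Lemma~\ref{lem:accuracy}.
\end{proof}

The continuous random variables can be generated digit by digit until all comparisons $F(p)\ge\theta$ are decided.
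In expectation this needs a number of digits polynomial in the size of the recursion.
Running times below are expected running times.

\section{From Potentials to Periodic Timetables}\label{sec:timetables}

\subsection{The Minimum Violation Problem}

Large right-hand sides are handled by the bit scaling used in Goldberg's shortest path algorithm \cite{Goldberg}.

\begin{theorem}\label{thm:violation}
Consider a minimum violation problem with finite optimum $\OPT$ and all right-hand sides at least $-C$, where $C\ge1$.
A potential of expected cost at most $2\alpha(1+\log_2C)\,\OPT$ can be found in time $n^{O(D)}$ times a polynomial in the input size.
\end{theorem}

\begin{proof}
For $k=\lfloor\log_2C\rfloor+1,\dots,0$ we maintain a potential $\pi^k$ that satisfies all constraints not yet discarded, with right-hand sides $\lceil c/2^k\rceil$.
At the start the zero potential will do.
Given $\pi^{k+1}$, consider the surviving constraints with right-hand sides
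\[
c'=\lceil c/2^k\rceil-2\bigl(\pi^{k+1}_{v'}-\pi^{k+1}_v\bigr)\ge-1 .
\]
Those satisfied by a fixed optimal solution of the original problem contain no negative cycle with respect to $c'$.
By shortest paths, they have a solution $\pi'\in\{0,\dots,n\}^V$.

Replace each $c'$ by $\min\{c',n\}$ and merge identical constraints, adding their weights.
At most $n^4$ constraints remain.
Let $b\le\OPT$ be the largest weight of one violated by $\pi'$, or $0$ if there is none.
Minimise the expected violated weight over the pseudo-distributions of degree $D$ that never violate a constraint heavier than $b$.
The value is at most $\OPT$.
Theorem~\ref{thm:rounding} gives a potential $\hat\pi$ that violates expected weight at most $\alpha\,\OPT+b\le2\alpha\,\OPT$.

We try all candidates for $b$ and keep the best outcome.
Then we discard the violated constraints and put $\pi^k=2\pi^{k+1}+\hat\pi$.
The final potential $\pi^0$ violates only discarded constraints.
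\end{proof}

Two choices of parameters are of interest.
For the first, let $g=\lceil(\log n/\log\log n)^{1/3}\rceil$, and let $K$ be the least power of two with $K\ge(\log_2n)^{10g}$.
Then $H=O(\log n/(g\log\log n))$, so $D=O(\log n/\log\log n)$ and
\begin{equation}\label{eq:alpha}
\log\alpha=O\Bigl(g\log\log n+\frac{\log n}{g^2}\Bigr)=O\bigl((\log n)^{1/3}(\log\log n)^{2/3}\bigr).
\end{equation}
For the second, fix $\varepsilon\in(0,1)$ and let $g=2$ and $K=\Theta(n^{\varepsilon/13})$.
Then $D=O(1/\varepsilon)$ and $\alpha=O(n^{12\varepsilon/13})$.

\begin{corollary}
Let $\alpha$ be as in \eqref{eq:alpha}, and let $C\ge2$.
The following problems, with nonnegative integer data, have randomised quasi-polynomial $O(\alpha\log C)$-approximations:
\begin{enumerate}[(a)]
\item finding a lightest set of edges in a directed or undirected graph on $n$ vertices that meets all paths of length less than $C$ from a given source to a given sink;
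\item the discrete time-cost tradeoff problem with $n$ jobs and deadline $C$.
\end{enumerate}
The length bound and the deadline are met exactly.
\end{corollary}

\begin{proof}
For (a), every arc bounds the potential difference along it by its length, and an undirected edge gives two such constraints.
A constraint of infinite weight requires a difference of at least $C$ from the source to the sink.

For (b), give every job a start and an end variable, and give infinite weight to the precedences and the deadline.
Suppose a job has durations $t_1<\dots<t_r\le C$ with costs $b_1>\dots>b_r$.
Require duration at least $t_1$ with infinite weight, and at least $t_{k+1}$ with weight $b_k-b_{k+1}$.
The violated weight is the cost of the job minus the unavoidable $b_r$.
\end{proof}

\subsection{Lifting from the Torus}

Let $(G,T,\ell,u,w)$ be a feasible reduced instance.
We contract the fixed arcs and drop the loops, whose slack is constant.
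Treating components separately, we may assume that $G$ is connected and all arcs are free.
Let $\pi^*$ be an optimal timetable, with slack $y^*$ and value $\OPT$.
We write $\|x\|$ for the distance from $x$ to $T\Z$.

We first ignore the asymmetry of Example~\ref{ex:triangle}.
By \cite{EEST}, every connected multigraph on $n$ vertices with positive lengths has a spanning tree of average stretch $O(\log^3n)$, computable in polynomial time.
Given lengths $y\ge0$, contract the arcs of length zero and apply this with $1+\lfloor|A|w_ay_a/w^\top y\rfloor$ copies of each other arc (one copy if $w^\top y=0$).
We obtain a spanning tree $\mathcal S$ with
\begin{equation}\label{eq:stretch}
\sum_{a\in A}w_a\operatorname{dist}_{\mathcal S,y}(a)\le O(\log^3n)\;w^\top y,
\end{equation}
where $\operatorname{dist}_{\mathcal S,y}(a)$ is the length of the tree path between the ends of $a$.

\begin{lemma}\label{lem:reference}
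One can compute in polynomial time a timetable $\pi^\circ$ and integers $c_a\equiv\ell_a-\pi^\circ_{v'}+\pi^\circ_v \pmod T$, for $a=(v,v')$, such that $\sum_aw_a|c_a|\le O(\log^3n)\,\OPT$.
\end{lemma}

\begin{proof}
Every oriented cycle $\gamma\in\{-1,0,1\}^A$ satisfies $\gamma^\top(y^*+\ell)\equiv0\pmod T$.
So $y^*$ satisfies the inequalities
\begin{equation}\label{eq:cycle}
\sum_{a\colon\gamma_a\ne0}y_a\ge\|\gamma^\top\ell\| .
\end{equation}
For $b=0,1,2,4,\dots$ run the ellipsoid method \cite{GLS} on the system consisting of \eqref{eq:cycle}, $0\le y\le T$ and $w^\top y\le b$.
At a query point $y$ that meets the last two conditions, compute a tree as in \eqref{eq:stretch} and test \eqref{eq:cycle} on its fundamental cycles only.
Return a violated inequality if there is one, and stop otherwise.
The system is feasible for $b\ge\OPT$, so we stop with $w^\top y\le2\,\OPT$.

Let $\pi^\circ$ have slack zero on the final tree $\mathcal S$, and choose each $c_a$ of least absolute value.
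Then $c_a=0$ on the tree.
For a co-tree arc $a$ with fundamental cycle $\gamma$, we have $|c_a|=\|\gamma^\top\ell\|\le y_a+\operatorname{dist}_{\mathcal S,y}(a)$.
Now apply \eqref{eq:stretch}.
\end{proof}

It remains to correct $\pi^\circ$ by a potential.

\begin{theorem}\label{thm:pesp}
There is a randomised algorithm that, given a feasible reduced PESP instance with $n$ events and period $T$, finds a feasible timetable of expected weighted slack at most
\[
\exp\bigl(O\bigl((\log n)^{1/3}(\log\log n)^{2/3}\bigr)\bigr)\cdot\log T\cdot\OPT .
\]
Its running time is $n^{O(\log n/\log\log n)}$ times a polynomial in the binary input size.
For every fixed $\varepsilon>0$, the factor $O(n^\varepsilon\log T)$ is achieved in polynomial time.
\end{theorem}

\begin{proof}
Take $\pi^\circ$ and $c$ from Lemma~\ref{lem:reference}.
For $\eta\in\Z^V$ and $a=(v,v')$ let $x_a=\eta_{v'}-\eta_v-c_a$.
The slack of the timetable $\pi^\circ+\eta$ on $a$ is $[x_a]_T$.
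For each arc impose the difference constraints
\[
x_a\ge0\ \text{ with weight }Tw_a,\qquad x_a\le2^k-1\ \text{ with weight }2^kw_a\quad(1\le2^k\le T).
\]
Their violated weight is $w_a\psi(x_a)$, where $\psi(x)=T$ for $x<0$, and
\[
\min\{x,T\}\le\psi(x)\le2\min\{x,T\}\qquad\text{for }x\ge0 .
\]
In particular $\psi(x)\ge[x]_T$, so the cost of $\eta$ bounds the weighted slack of $\pi^\circ+\eta$.

To bound the optimum of this minimum violation problem, take $\eta_v=[\pi^*_v-\pi^\circ_v+\phi]_T$ with $\phi$ uniform in $\{0,\dots,T-1\}$.
Then $\eta_{v'}-\eta_v\equiv y^*_a+c_a\pmod T$, and equality fails with probability at most $|y^*_a+c_a|/T$.
When equality holds, $x_a=y_a^*$.
Hence
\[
\E\,\psi(x_a)\le2y_a^*+2\bigl(y^*_a+|c_a|\bigr),
\]
and the optimum is $O(\log^3n)\,\OPT$.
All right-hand sides are at least $-T$.
Theorem~\ref{thm:violation} now gives the factor $O(\alpha\log^3n\log T)$, and the two choices of parameters following that theorem give the two statements.
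\end{proof}

\section{Outlook}\label{sec:outlook}

The constants in the algorithm are far too large for practical use.
It would be interesting to test whether low levels of the Sherali--Adams hierarchy already select good starting polytropes for the tropical neighbourhood search of \cite{BLM}.

Our analysis stops short of a polylogarithmic factor.
Lemma~\ref{lem:live} loses only $O(g\tau)$ over $g$ scales, but every inner word, live or not, pays for its reserve.
This is why we need $K\ge\tau^g$, and it is what fixes the exponent $1/3$.
A reserve that is charged only to live words would remove this bottleneck.

Finally, the rounding needs the joint law of all anchors along a path.
Replacing it by marginals of bounded degree would make the first algorithm of Theorem~\ref{thm:pesp} polynomial.

\end{document}
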